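\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\title{Higher rank Anosov actions of class $C^1$\\ on exotic tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\RR{{\mathbb R}} \def\TT{{\mathbb T}} \def\ZZ{{\mathbb Z}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\GL}{GL}

\newtheorem*{mainthm}{Main theorem}
\newtheorem{ques}{Question}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}

\begin{document}
\maketitle

\begin{abstract}
For every $k\geq 2$, we construct a manifold that is homeomorphic but not diffeomorphic to a torus, and on it a volume preserving $C^1$ action of $\ZZ^k$ whose non-trivial elements are all Anosov. Thus the global rigidity of higher rank Anosov actions fails in class $C^1$, even for the underlying manifold. We also show that such examples need Lyapunov exponents of high multiplicity.
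\end{abstract}

\section*{Introduction}

An action of $\ZZ^k$ on a closed manifold is \emph{Anosov} if one of its elements is an Anosov diffeomorphism. The basic examples are generated by commuting automorphisms of a torus, or by affine maps of an infranilmanifold. A \emph{rank one factor} is a factor of the action of a finite index subgroup, not reduced to a point, on which this subgroup acts through a cyclic group.

A single Anosov diffeomorphism can be perturbed freely. For $k\geq 2$, on the contrary, Katok and Spatzier conjectured that a smooth Anosov action without rank one factor is smoothly conjugate, up to a finite cover, to an affine action. After the local results of \cite{KL,KSp}, this was proved on tori and nilmanifolds by Fisher, Kalinin and Spatzier \cite{FKS} when every Weyl chamber contains an Anosov element, and by Rodriguez Hertz and Wang \cite{RW} in general. See \cite{SV} for totally Cartan actions on arbitrary manifolds.

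These theorems restrict the manifold as well as the action. An \emph{exotic torus} is a smooth manifold homeomorphic but not diffeomorphic to $\TT^n$. Farrell and Jones \cite{FJ}, and later Farrell and Gogolev \cite{FG}, built Anosov diffeomorphisms of exotic tori. By \cite{FKS,RW}, no exotic torus of dimension at least $5$ carries a smooth Anosov action whose linear part has no rank one factor.

The definition of an Anosov action involves only one derivative, and it is not clear how much rigidity to expect in this regularity.
\begin{itemize}
\item The proofs of smooth rigidity need at least a H\"older continuous derivative.
\item However, the topological classification on tori \cite{Fr,Ma} holds in class $C^1$, as does part of the rigidity theory of lattice actions \cite{BDZ}. Moreover, the diffeomorphism type of a manifold is a discrete invariant that is already determined by its $C^1$ structure.
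\end{itemize}

\begin{ques}\label{q.main}
Does global rigidity hold for higher rank Anosov actions of class $C^1$? Does such an action at least force the smooth structure of a torus to be standard?
\end{ques}

We answer both parts in the negative. The conjecture of Katok and Spatzier itself concerns smooth actions and is not affected.

\begin{mainthm}
Let $k\geq 2$, and let $n\geq 8k+9$ be congruent to $1$ or $2$ modulo $8$. There exist an exotic torus $M$ of dimension $n$ and an action $\alpha\colon\ZZ^k\to\Diff^1(M)$ such that:
\begin{itemize}
\item $\alpha(\gamma)$ is Anosov for every $\gamma\neq 0$;
\item $\alpha$ preserves a smooth volume and has no rank one factor;
\item $\alpha$ is not $C^1$-conjugate to an affine action on an infranilmanifold, even after passing to a finite index subgroup and to a finite cover.
\end{itemize}
\end{mainthm}

The manifold $M$ is the connected sum of $\TT^n$ and a homotopy sphere. We say that a homotopy $n$-sphere $\Sigma$ \emph{comes from the $q$-disc} if it is obtained by gluing two $n$-discs along a diffeomorphism of $S^{n-1}$ that has compact support in a chart $\RR^{n-1-q}\times\RR^q$ and has the form
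$$(s,y)\mapsto (s,f_s(y))$$
in this chart. These spheres form one of the groups of Gromoll's filtration \cite{Gr}. Crowley, Schick and Steimle \cite{CSS} found exotic spheres of arbitrarily large dimension that come from the $6$-disc. We combine their result with the following one.

\begin{theo}\label{t.graft}
Let $2\leq m<n$ and let $\rho\colon\ZZ^k\to\GL(n,\ZZ)$ be a homomorphism. Assume that, in some basis of $\RR^n$, every $\rho(\gamma)$ is diagonal with positive entries, the first $m$ of which are equal. Let $\Sigma$ be a homotopy $n$-sphere that comes from the $(m-1)$-disc.

Then there is a homeomorphism $h\colon\TT^n\to\TT^n\#\Sigma$ such that:
\begin{enumerate}
\item $h$ is bi-Lipschitz, is a $C^\infty$ diffeomorphism outside the origin, and sends the Haar measure to a smooth volume;
\item every $\alpha(\gamma)=h\circ\rho(\gamma)\circ h^{-1}$ is a $C^1$ diffeomorphism, whose derivative has modulus of continuity $O(1/|\log d|)$ as $d\to0$;
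\item $\alpha(\gamma)$ is Anosov whenever $\rho(\gamma)$ is hyperbolic.
\end{enumerate}
\end{theo}

The use of Gromoll's filtration to change the smooth structure without destroying hyperbolicity is due to \cite{FJ,FG}. Here the commutation relations must be kept as well. For this reason we leave the maps $\rho(\gamma)$ as they are and change only the chart at their common fixed point. The new chart twists the spheres of the multiple eigenspace, and the twist depends on \emph{ratios of logarithms} of the coordinates. These ratios are asymptotically invariant under all positive diagonal matrices at once. The twist is thus spread over more and more scales as one approaches the fixed point. That such spreading is cheap in the $C^1$ topology, because conjugation by a homothety preserves $C^1$ sizes, is a principle used in \cite{BCVW} to cancel Mather invariants.

A single $C^1$ diffeomorphism is always a $C^1$-limit of smooth ones. Our examples show that two commuting Anosov diffeomorphisms cannot always be smoothed together.

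\begin{theo}\label{t.approx}
The action $\alpha$ of the main theorem has a $C^1$-neighborhood, in the space of $\ZZ^k$-actions on $M$, that contains no $C^\infty$ action.
\end{theo}

The linear parts of our examples have a common eigenspace of dimension at least $7$. Some multiplicity is necessary. Given commuting hyperbolic matrices $A_1,\dots,A_r\in\GL(n,\ZZ)$, with stable and unstable spaces $V_i^s,V_i^u$, put
$$V_\sigma=V_1^{\sigma_1}\cap\dots\cap V_r^{\sigma_r}\qquad\text{for }\sigma\in\{s,u\}^r.$$
If the $A_i$ belong to a $\ZZ^k$-action and represent all its Weyl chambers, the non-zero $V_\sigma$ are its coarse Lyapunov spaces.

\begin{theo}\label{t.low}
Let $M$ be a smooth manifold of dimension $n\geq5$, and let $h\colon\TT^n\to M$ be a homeomorphism such that every $h\circ A_i\circ h^{-1}$ is a $C^1$ Anosov diffeomorphism. If $\dim V_\sigma\leq 3$ for all $\sigma$, then $h$ is isotopic to a diffeomorphism.
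\end{theo}

So the second part of Question~\ref{q.main} has a positive answer for totally Cartan actions. Two ranges are not covered by our results.

\begin{ques}
Does Theorem~\ref{t.low} remain true if the bound $3$ is replaced by $4$, $5$ or $6$?
\end{ques}

\begin{ques}
Can the derivatives in the main theorem have modulus of continuity $o(1/|\log d|)$?
\end{ques}

\section{A twisted chart at a fixed point}\label{s.chart}

In this section we fix $2\leq m<n$ and a homotopy $n$-sphere $\Sigma$ that comes from the $(m-1)$-disc. We put $\ell=n-m$ and write the points of $\RR^n=\RR^m\times\RR^\ell$ as $x=(u,v)$. We denote by $B$ the open Euclidean unit ball and by $e_1,\dots,e_\ell$ the standard basis of $\{0\}\times\RR^\ell$.

\subsection{Preparation of a family of diffeomorphisms}

Let $Q=[\frac13,\frac23]^\ell$. A family $(\varphi_s)_{s\in\RR^\ell}$ of diffeomorphisms of $S^{m-1}$ is \emph{admissible} if $\varphi_s(\theta)$ is smooth in $(s,\theta)$ and $\varphi_s$ is the identity for $s\notin Q$.

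By assumption, $\Sigma$ is defined by a compactly supported family $(f_s)_{s\in\RR^\ell}$ of diffeomorphisms of $\RR^{m-1}$. After an affine change of the parameter, and after identifying $\RR^{m-1}$ with an open disc $D\subset S^{m-1}$, it becomes an admissible family $(\varphi^0_s)$.

\begin{lemm}\label{l.moser}
There is a smooth path of admissible families joining $(\varphi^0_s)$ to a family $(\varphi_s)$ whose elements preserve the round volume form $\omega$ of $S^{m-1}$.
\end{lemm}

\begin{proof}
We apply Moser's argument \cite{Mo} with parameters. The forms $\omega_s=(\varphi^0_s)^*\omega$ and $\omega$ define the same orientation and have the same integral. The Hodge primitive $\eta_s$ of $\omega_s-\omega$ depends smoothly on $s$ and vanishes for $s\notin Q$.

For $z\in[0,1]$, put $\omega_{s,z}=(1-z)\omega+z\omega_s$. Let $\mu_{s,z}$ be the isotopy, starting at the identity, generated by the vector fields $X_{s,z}$ such that $\iota_{X_{s,z}}\omega_{s,z}=-\eta_s$. Then $\mu_{s,z}^*\omega_{s,z}=\omega$, and the families $(\varphi^0_s\circ\mu_{s,z})_s$ form the required path.
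\end{proof}

\subsection{Logarithmic coordinates}

On the open set $\Omega=\{(u,v):\ 0<|u|<1,\ 0<v_j<1\text{ for all }j\}$ we use the smooth coordinates
$$t=\log\frac1{|u|}\in(0,\infty),\qquad s_j=\frac{\log v_j}{\log|u|}\in(0,\infty),\qquad \theta=\frac u{|u|}\in S^{m-1}.$$
We also write $\tau=1/t$. Define $\Psi\colon B\to B$ by
$$\Psi(u,v)=\begin{cases}\big(|u|\,\varphi_s(\theta),\,v\big)&\text{on }B\cap\Omega,\\ (u,v)&\text{on }B\setminus\Omega.\end{cases}$$
This map is a bijection, and its inverse is given by the same formula with $\varphi_s^{-1}$ in place of $\varphi_s$.

All our estimates take place in the region
$$\Omega'=\{x\in\Omega:\ t\geq1,\ s\in[\tfrac14,\tfrac34]^\ell\}.$$
Derivatives $D^i$ are taken with respect to the Euclidean coordinates, and $C$ denotes various constants.

\begin{lemm}\label{l.coord}
On $\Omega'$, for $i=1,2$, we have
$$|D^i\theta|+|D^i\tau|+|D^is|\leq C|u|^{-i}\qquad\text{and}\qquad |D^i(\tau|u|)|\leq C\tau|u|^{1-i}.$$
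\end{lemm}

\begin{proof}
By homogeneity, the $i$-th derivatives of $\theta$ and of $t=-\log|u|$ are $O(|u|^{-i})$. Since $t\geq1$, the same holds for $\log\tau=-\log t$. It also holds for $\log\log(1/v_j)$, because on $\Omega'$ we have $v_j=|u|^{s_j}\geq|u|$ and $\log(1/v_j)=ts_j\geq\frac14$.

Now if $D^i\log w=O(|u|^{-i})$ for $i=1,2$, then $D^iw=O(w|u|^{-i})$ for $i=1,2$. We apply this to $w=\tau|u|$ and to the bounded functions $w=\tau$ and $w=s_j=\tau\log(1/v_j)$.
\end{proof}

\begin{lemm}\label{l.psi}
The map $\Psi$ is a homeomorphism of $B$ that preserves the Euclidean norm and the Lebesgue measure. It is a $C^\infty$ diffeomorphism of $B\setminus\{0\}$. Moreover:
\begin{itemize}
\item $D\Psi$ and $D(\Psi^{-1})$ are bounded on a punctured neighborhood of $0$;
\item $D\Psi(x)$ preserves $\RR^m\times\{0\}$, and $D\Psi(x)e_j\to e_j$ as $x\to0$.
\end{itemize}
\end{lemm}

\begin{proof}
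The map $\Psi$ is the identity outside the set
$$K=\{(u,v)\in B:\ |u|^{2/3}\leq v_j\leq|u|^{1/3}\text{ for all }j\}.$$
This set is closed in $B$, and $K\setminus\{0\}\subset\Omega$. Hence $\Psi$ and $\Psi^{-1}$ are smooth on $B\setminus\{0\}$. They preserve $|u|$ and $v$, hence the norm, and so they are continuous at $0$. On each sphere on which $|u|$ and $v$ are constant, $\Psi$ acts by a single map $\varphi_s$ or by the identity. Since $\varphi_s$ preserves $\omega$, the map $\Psi$ preserves the Lebesgue measure.

Near the origin, $K\setminus\{0\}$ lies in $\Omega'$, so Lemma~\ref{l.coord} bounds $D\Psi$ and $D(\Psi^{-1})$. As $\Psi$ preserves $v$, its derivative preserves $\RR^m\times\{0\}$. Finally $\partial s_j/\partial v_j=-\tau/v_j$, so on $K\cap\Omega'$
$$|D\Psi(x)e_j-e_j|\leq C\,\frac{\tau|u|}{v_j}\leq C|u|^{1/3}.\qedhere$$
\end{proof}

\subsection{Diagonal maps in the twisted chart}

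The next proposition is the heart of the construction. Note that $\Psi$ does not depend on the matrix $A$.

\begin{prop}\label{p.c1}
Let $A(u,v)=(e^au,e^{b_1}v_1,\dots,e^{b_\ell}v_\ell)$, with $a\in\RR$ and $b\in\RR^\ell$. Then $g=\Psi\circ A\circ\Psi^{-1}$ is of class $C^1$ near $0$, and $Dg(0)=A$. Furthermore, for distinct $x,y$ close to $0$,
$$|Dg(x)-Dg(y)|\leq\frac C{\big|\log|x-y|\big|}.$$
\end{prop}

\begin{proof}
We work in a small ball centered at $0$, and put $R=g-A$. This map is continuous, and is smooth outside $0$. Since $A$ preserves the set $\{u\neq0,\ v_1>0,\dots,v_\ell>0\}$, the map $R$ vanishes outside $\Omega$. On $\Omega$, the map $A$ reads
$$(t,s,\theta)\mapsto(t-a,s',\theta),\qquad\text{where}\quad s'=\frac{ts-b}{t-a}=s+\tau\,\frac{as-b}{1-a\tau}.$$
Consequently
$$R(x)=\big(e^a|u|\,F(\tau,s,\theta),\,0\big),\qquad F(\tau,s,\theta)=\varphi_{s'}\circ\varphi_s^{-1}(\theta)-\theta\in\RR^m.$$

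For $\tau_0$ small, $F$ is smooth on $[0,\tau_0]\times\RR^\ell\times S^{m-1}$. It vanishes unless $s\in Q$ or $s'\in Q$. Since $s=s'-\tau(as'-b)$, either condition forces $s\in[\frac14,\frac34]^\ell$ if $\tau_0$ is small enough. The function $F$ also vanishes for $\tau=0$, because then $s'=s$. Therefore $F=\tau F_1$, where $F_1$ is smooth and compactly supported. Thus $R$ vanishes outside $\Omega'$, and on $\Omega'$ its first component is $e^a\,\tau|u|\,F_1(\tau,s,\theta)$. Lemma~\ref{l.coord} gives
\begin{equation}\label{e.R}
|D^iR(x)|\leq\frac{C\,|u|^{1-i}}{\log(1/|u|)}\qquad\text{for }i=0,1,2\text{ and }u\neq0.
\end{equation}
The closure of $\Omega'$ meets $\{u=0\}$ only at the origin, so $R$ vanishes near every other point of $\{u=0\}$. As $|u|\leq|x|$, we deduce from \eqref{e.R} that $R(x)=o(|x|)$ and that $DR(x)\to0$ as $x\to0$. Hence $g$ is $C^1$ and $Dg(0)=A$.

Let $d=|x-y|$. If $|u|\leq\sqrt d$ at some point of the segment $[x,y]$, then $|u|\leq2\sqrt d$ at both endpoints. In this case \eqref{e.R} with $i=1$ bounds $|DR(x)|$ and $|DR(y)|$ by $C/|\log d|$. Otherwise \eqref{e.R} with $i=2$ gives $|D^2R|\leq C/\sqrt d$ along the segment, so that $|DR(x)-DR(y)|\leq C\sqrt d$.
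\end{proof}

\subsection{The gluing map}

Let $S\subset B$ be the sphere of radius $\frac12$. By Lemma~\ref{l.psi}, the map $\Psi$ restricts to a diffeomorphism of $S$.

\begin{lemm}\label{l.glue}
Gluing two discs along $\Psi|_S$ gives $\Sigma$, up to orientation.
\end{lemm}

\begin{proof}
The definition of $\Psi$ makes sense for any admissible family, and the path of Lemma~\ref{l.moser} gives an isotopy between the corresponding diffeomorphisms of $S$. So we may replace $(\varphi_s)$ by $(\varphi^0_s)$.

On $\Omega$ we have $|x|^2=e^{-2t}+\sum_je^{-2ts_j}$. For fixed $s$, this function of $t$ has negative derivative and decreases from $\ell+1$ to $0$. Hence $(s,\theta)$ is a diffeomorphism from $S\cap\Omega$ onto $(0,\infty)^\ell\times S^{m-1}$. In these coordinates $\Psi|_S$ has compact support in the open disc $(0,1)^\ell\times D$, where it is the map $(s,\theta)\mapsto(s,\varphi^0_s(\theta))$ that defines $\Sigma$. The lemma follows, because two embeddings of a closed $(n-1)$-disc in $S$ with the same orientation are ambient isotopic.
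\end{proof}

\section{Anosov actions on exotic tori}

\subsection{Changing the smooth structure}

\begin{proof}[Proof of Theorem~\ref{t.graft}]
We use linear coordinates $(u,v)$ on $\RR^n$ associated with the given basis, scaled so that $B$ projects injectively to $\TT^n$. Every $\rho(\gamma)$ then has the form considered in Proposition~\ref{p.c1}.

Let $M$ be the topological manifold $\TT^n$, with the atlas formed by the usual charts of $\TT^n\setminus\{0\}$ and by the chart $\Psi\colon B\to B$. This atlas is smooth by Lemma~\ref{l.psi}. Let $h\colon\TT^n\to M$ be the identity map.

The ball bounded by $S$ is a smooth disc in $M$, parametrized by $\Psi^{-1}$. So $M$ is obtained from $\TT^n$ by removing this ball and gluing it back along $\Psi^{-1}|_S$. By Lemma~\ref{l.glue}, $M$ is diffeomorphic to $\TT^n\#(\pm\Sigma)$. Replacing $(\varphi_s)$ by $(\varphi_s^{-1})$ changes the sign, so we may assume that $M=\TT^n\#\Sigma$.

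Item (1) follows from Lemma~\ref{l.psi}. The map $\alpha(\gamma)$ fixes $0$ and is smooth elsewhere. In the chart at $0$ it reads $\Psi\circ\rho(\gamma)\circ\Psi^{-1}$. Proposition~\ref{p.c1}, applied to $\rho(\gamma)$ and to its inverse, gives item (2).

Assume that $\rho(\gamma)$ is hyperbolic, with stable and unstable spaces $V^s,V^u$. These spaces define an invariant splitting of the tangent bundle of $M\setminus\{0\}$. Each of them is spanned by some of the $e_j$, possibly together with $\RR^m\times\{0\}$. By Lemma~\ref{l.psi}, the spaces $D\Psi(x)V^s$ and $D\Psi(x)V^u$ tend to $V^s$ and $V^u$ as $x\to0$. Hence the splitting extends to a continuous invariant splitting of $TM$.

By the same lemma, a Riemannian metric on $M$ is uniformly comparable to the flat metric on $M\setminus\{0\}$. So the exponential estimates for $\rho(\gamma)$ hold for $\alpha(\gamma)$ on $M\setminus\{0\}$, up to a multiplicative constant. They hold at $0$ by continuity. This proves item (3).
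\end{proof}

\subsection{Choice of the linear action and of the sphere}

We fix $k$ and $n$ as in the main theorem.

\begin{lemm}\label{l.linear}
There is a homomorphism $\rho\colon\ZZ^k\to\GL(n,\ZZ)$ that satisfies the hypothesis of Theorem~\ref{t.graft} with $m=7$, and such that $\rho(\gamma)$ is hyperbolic for every $\gamma\neq0$.
\end{lemm}

\begin{proof}
Choose totally real number fields of degrees $k+1$ and $n-7(k+1)$, with rings of integers $\mathcal O$ and $\mathcal O'$. Both degrees exceed $k$. By Dirichlet's theorem, $\ZZ^k$ embeds in the group of squares of units of each ring. We let it act by multiplication on $\mathcal O^7\oplus\mathcal O'\simeq\ZZ^n$.

The real embeddings of the two fields diagonalize this action, and each embedding of the first field gives seven equal diagonal entries. The entries of $\rho(\gamma)$ are images of squares of units, so they are positive. For $\gamma\neq0$ they differ from $1$, since a field embedding is injective.
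\end{proof}

Let $\widehat{\mathcal A}\colon\Omega^{\mathrm{Spin}}_*\to KO_*$ be the Atiyah--Milnor--Singer invariant, also called the $\alpha$-invariant. It is a homomorphism of graded rings defined on the spin bordism ring \cite[Chapter II, \S7]{LM}. We use the following result.

\begin{theo}[Crowley--Schick--Steimle \cite{CSS}]\label{t.css}
For every $n\geq9$ congruent to $1$ or $2$ modulo $8$, there is a homotopy $n$-sphere $\Sigma$ that comes from the $6$-disc and satisfies $\widehat{\mathcal A}(\Sigma)\neq0$.
\end{theo}

\begin{lemm}\label{l.exotic}
For such a sphere, $\TT^n\#\Sigma$ is not diffeomorphic to $\TT^n$.
\end{lemm}

\begin{proof}
Every spin structure on $\TT^n$, for either orientation, is a product of spin structures on $\TT^3$ and $\TT^{n-3}$. As $KO_3=0$, its invariant $\widehat{\mathcal A}$ vanishes. On the other hand, $\TT^n\#\Sigma$ has a spin structure for which it is spin bordant to the disjoint union of $\TT^n$ and $\Sigma$. The invariant of this structure is $\widehat{\mathcal A}(\Sigma)\neq0$.
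\end{proof}

\subsection{End of the proof of the main theorem}

Let $M=\TT^n\#\Sigma$ and $\alpha$ be given by Theorem~\ref{t.graft}, for the action $\rho$ of Lemma~\ref{l.linear} and the sphere $\Sigma$ of Theorem~\ref{t.css}. Then $M$ is an exotic torus, $\alpha$ preserves a smooth volume, and $\alpha(\gamma)$ is Anosov for $\gamma\neq0$.

On a rank one factor, some $\gamma\neq0$ would act trivially, since $k\geq2$. The factor map would be invariant under $\alpha(\gamma)$, which is topologically transitive, and so would be constant. Hence there is no such factor. The last assertion of the main theorem follows from the next lemma.

\begin{lemm}\label{l.affine}
Let $f\in\Diff^1(M)$ be topologically conjugate to a hyperbolic automorphism $A$ of $\TT^n$. Then no lift of $f$ to a connected finite cover of $M$ is $C^1$-conjugate to an affine map of an infranilmanifold.
\end{lemm}

\begin{proof}
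Let $h\colon\TT^n\to M$ conjugate $A$ to $f$. Assume that a lift $f'\colon M'\to M'$ is conjugate, by a $C^1$ diffeomorphism $H$, to an affine map of an infranilmanifold. The latter has abelian fundamental group, so it is a flat torus. Lift $h$ to a homeomorphism $h'\colon T'\to M'$, where $T'$ is a finite cover of $\TT^n$. Then $(h')^{-1}\circ f'\circ h'$ is a lift of $A$, hence an affine map with linear part $A$.

The homeomorphism $H\circ h'$ thus conjugates two affine maps of tori. Write a lift of it to $\RR^n$ as $L+w$, with $L$ linear and invertible and $w$ periodic. The conjugacy equation shows that the second affine map has linear part $A'=LAL^{-1}$. It also shows that, for some vector $c$ and all $x,y$,
$$w(Ax+c)-w(Ay+c)=A'\big(w(x)-w(y)\big).$$
So the full orbit of $w(x)-w(y)$ under the hyperbolic matrix $A'$ is bounded, and $w$ is constant.

Therefore $H\circ h'$ is affine, so $h'$ and $h$ are $C^1$ diffeomorphisms. Two smooth manifolds that are $C^1$-diffeomorphic are diffeomorphic, and this contradicts Lemma~\ref{l.exotic}.
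\end{proof}

\subsection{Absence of smooth approximations}

We need the following case of the theorem of Rodriguez Hertz and Wang.

\begin{theo}[\cite{RW}]\label{t.rw}
Let $\beta$ be a $C^\infty$ Anosov action of $\ZZ^k$, $k\geq2$, on the standard torus $\TT^n$. If every non-zero element acts on $H_1(\TT^n,\ZZ)$ by a hyperbolic matrix, then $\beta$ is $C^\infty$-conjugate to an affine action.
\end{theo}

\begin{proof}[Proof of Theorem~\ref{t.approx}]
Let $\beta$ be a $C^\infty$ action on $M$ that is $C^1$-close to $\alpha$ on the generators of $\ZZ^k$, and let $\gamma$ be one of these generators. Then $\beta$ acts on $H_1(M,\ZZ)=\ZZ^n$ by $\rho$. By structural stability, $\beta(\gamma)$ is Anosov and topologically conjugate to $\rho(\gamma)$. Its fixed points form a finite non-empty $\beta$-invariant set, so a finite index subgroup $\Gamma\subset\ZZ^k$ has a fixed point $p$.

Let $N$ be the order of $\Sigma$ in the finite group of homotopy $n$-spheres \cite{KM}, and let $M'$ be the cover of $M$ associated with $N\ZZ^n$. It is the connected sum of a torus and $N^n$ copies of $\Sigma$, hence a standard torus. The lifts of the elements of $\beta(\Gamma)$ that fix a chosen point above $p$ form an Anosov action of $\Gamma$ on $M'$. By Theorem~\ref{t.rw}, this action is smoothly conjugate to an affine one. This contradicts Lemma~\ref{l.affine}, applied to a non-trivial power of $\beta(\gamma)$ that lies in $\beta(\Gamma)$.
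\end{proof}

\section{Rigidity of the smooth structure for small multiplicities}

We now prove Theorem~\ref{t.low}. Write $f_i=h\circ A_i\circ h^{-1}$ and fix a smooth Riemannian metric on $M$. For $x\in\TT^n$ and small $v\in\RR^n$, put
$$H_x(v)=\exp_{h(x)}^{-1}\big(h(x+v)\big)\in T_{h(x)}M.$$
We will show that $H_x$ is, to first order, a product of maps of the spaces $V_\sigma$.

\subsection{Reduction to smoothing theory}

A \emph{microbundle isomorphism} between two vector bundles over the same base is a germ, along the zero section, of a fiber preserving homeomorphism that fixes this section. For instance, $H=(H_x)$ is a microbundle isomorphism from $\TT^n\times\RR^n$ to $h^*TM$. It is the map induced by $h$ on tangent microbundles. We use two classical facts.

\begin{description}
\item[(a)] For $q\leq3$, the inclusion of $O(q)$ in the group of homeomorphisms of $(\RR^q,0)$ is a weak homotopy equivalence. This is elementary for $q\leq1$, and is due to Kneser \cite{Kn} for $q=2$ and to Hatcher \cite{Ha} for $q=3$. By Kister's theorem \cite{Ki}, it follows that any microbundle isomorphism between vector bundles of rank at most $3$ over a finite complex is isotopic to a linear isomorphism.
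\item[(b)] Consider a homeomorphism between closed smooth manifolds of dimension at least $5$. If the isomorphism it induces on tangent microbundles is isotopic to a linear isomorphism, then the homeomorphism is isotopic to a diffeomorphism. This is contained in the classification of smooth structures by Kirby and Siebenmann \cite[Essays I and IV]{KS}.
\end{description}

Theorem~\ref{t.low} follows at once from (a), (b) and the next proposition.

\begin{prop}\label{p.split}
There are a continuous splitting $TM=\bigoplus_\sigma E_\sigma$ and microbundle isomorphisms $G^\sigma\colon\TT^n\times V_\sigma\to h^*E_\sigma$ such that $H$ is isotopic to $\bigoplus_\sigma G^\sigma$.
\end{prop}

\subsection{The joint splitting}

Let $P_i^s,P_i^u$ be the projections associated with the Anosov splitting $TM=E_i^s\oplus E_i^u$ of $f_i$. As $f_j$ commutes with $f_i$, its derivative commutes with these projections. They are bounded, so they preserve the set of vectors whose forward iterates under $Df_j$ tend to $0$, and likewise for backward iterates. Hence all the projections commute. The products
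$$\pi_\sigma=P_1^{\sigma_1}\cdots P_r^{\sigma_r}$$
are therefore the projections of a continuous splitting $TM=\bigoplus_\sigma E_\sigma$. In the same way, $\RR^n=\bigoplus_\sigma V_\sigma$.

\begin{lemm}\label{l.cone}
For every $\varepsilon>0$ there is $\delta>0$ with the following property. If $x\in\TT^n$, $|v|,|v'|<\delta$ and $v'-v\in V_\sigma$, then $w=H_x(v')-H_x(v)$ satisfies
$$|w-\pi_\sigma w|\leq\varepsilon|w|.$$
\end{lemm}

\begin{proof}
Let $y=h(x+v)$ and $z=h(x+v')$, and assume that $\sigma_i=s$. Since $v'-v\in V_i^s$ and $h$ is uniformly continuous, the forward $f_i$-orbits of $y$ and $z$ stay within a distance $\eta$ that tends to $0$ with $\delta$. So $z$ belongs to the local stable manifold of size $\eta$ of $y$.

By the stable manifold theorem \cite{HP}, this manifold is, in the exponential chart at $y$, a graph over $E_i^s(y)$ whose Lipschitz constant tends to $0$ with $\eta$, uniformly in $y$. Moreover $E_i^s$ is continuous, and the derivative of the change of charts from $y$ to $h(x)$ is uniformly close to the parallel transport. Hence $|w-P_i^sw|=o(|w|)$, uniformly as $\delta\to0$.

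The case $\sigma_i=u$ is symmetric. We conclude with the identity
$$1-\pi_\sigma=\sum_{i=1}^rP_1^{\sigma_1}\cdots P_{i-1}^{\sigma_{i-1}}(1-P_i^{\sigma_i}).\qedhere$$
\end{proof}

Let $G^\sigma_x$ be the restriction of $\pi_\sigma\circ H_x$ to a small ball of $V_\sigma$. It is injective, by Lemma~\ref{l.cone} with $\varepsilon<1$. By invariance of domain, $\dim E_\sigma\geq\dim V_\sigma$. Both families of dimensions add up to $n$, so equality holds for every $\sigma$. By invariance of domain again, $G^\sigma=(G^\sigma_x)$ is a microbundle isomorphism. We set
$$G_x(v)=\sum_\sigma G_x^\sigma(v_\sigma)\qquad\text{for }v=\sum_\sigma v_\sigma,\quad v_\sigma\in V_\sigma.$$

\begin{lemm}\label{l.tangent}
We have $|H_x(v)-G_x(v)|=o(|G_x(v)|)$ as $v\to0$, uniformly in $x$.
\end{lemm}

\begin{proof}
Fix $\sigma$ and a small $\varepsilon>0$. Go from $0$ to $v$ by adding the components $v_\nu$, $\nu\in\{s,u\}^r$, one at a time and starting with $v_\sigma$. Let $w_\nu$ be the increment of $H_x$ when $v_\nu$ is added. Then
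$$H_x(v)=\sum_\nu w_\nu,\qquad \pi_\sigma w_\sigma=G^\sigma_x(v_\sigma).$$
For small $v$, Lemma~\ref{l.cone} gives $|w_\nu-\pi_\nu w_\nu|\leq\varepsilon|w_\nu|$. Put $W=\sum_\nu|w_\nu|$. Since $\pi_\nu\pi_{\nu'}=0$ for $\nu\neq\nu'$, we obtain, for every $\nu$,
\begin{equation}\label{e.proj}
|\pi_\nu H_x(v)-\pi_\nu w_\nu|\leq C\varepsilon W,
\end{equation}
where $C$ does not depend on $x$, $v$ or $\varepsilon$. It follows that
$$W\leq\varepsilon W+\sum_\nu|\pi_\nu w_\nu|\leq C|H_x(v)|+C\varepsilon W,$$
and so $W\leq C|H_x(v)|$ when $\varepsilon$ is small. Taking $\nu=\sigma$ in \eqref{e.proj} now gives
$$|\pi_\sigma H_x(v)-G^\sigma_x(v_\sigma)|\leq C\varepsilon|H_x(v)|.$$
Summing over $\sigma$, we get $|H_x(v)-G_x(v)|\leq C\varepsilon|H_x(v)|$. For small $\varepsilon$ this implies $|H_x(v)|\leq2|G_x(v)|$, and the lemma follows.
\end{proof}

\subsection{End of the proof of Theorem~\ref{t.low}}

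\begin{proof}[Proof of Proposition~\ref{p.split}]
By compactness, the open embeddings $J_x=H_x\circ G_x^{-1}$ are defined on balls of $T_{h(x)}M$ of a uniform radius. By Lemma~\ref{l.tangent}, they satisfy $J_x(w)=w+o(|w|)$ uniformly in $x$. Put
$$J^z_x(w)=z^{-1}J_x(zw)\quad\text{for }0<z\leq1,\qquad J^0_x(w)=w.$$
These maps are open embeddings that fix $0$, and $J^z_x(w)$ is continuous in $(z,x,w)$, also at $z=0$. Hence $(J^z_x\circ G_x)_{z\in[0,1]}$ is an isotopy of microbundle isomorphisms from $\bigoplus_\sigma G^\sigma$ to $H$.
\end{proof}

\end{document}
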